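\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title{The inverse resonance problem for analytic\\ obstacles in the plane without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a pair of strictly convex analytic obstacles in $\R^2$ is determined by its Dirichlet resonances among all such pairs, unless it belongs to one of countably many finite-dimensional families. No symmetry is assumed. We also prove that every pair, without exception, is determined by its resonances and finitely many Taylor coefficients of its boundary. The first result holds as well for the Dirichlet eigenvalues of bounded analytic domains with a simple, non-resonant bouncing ball orbit. The proof combines Hadamard's variational formula with Abel's elimination method, applied with respect to the number of iterations of the orbit.
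\end{abstract}

\section{Introduction}

This article concerns the recovery of an analytic plane curve from the wave invariants of one bouncing ball orbit. Zelditch \cite{Z2} showed that two convex analytic obstacles which are mirror images of each other are determined by their resonances among pairs with that symmetry. He asked whether the symmetry can be dropped, and how much of the Taylor series of the boundary is determined by a single orbit. We show that the symmetry can be dropped outside countably many finite-dimensional families. We also show that the orbit always determines the whole Taylor series once a finite part of it is given.

By an \emph{oval} we mean a compact convex set whose boundary is real analytic and has positive curvature. Let ${\mathcal C}$ be the class of obstacles $\Omega={\mathcal O}_+\cup{\mathcal O}_-$ formed by two disjoint ovals. Let ${\mathcal RES}(\Omega)$ denote the resonances of the exterior Dirichlet Laplacian, with multiplicity. Only those in a conic neighborhood of the real axis will be used.

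The shortest segment between the ovals carries a bouncing ball orbit $\gamma$, of length $2L$. We put the segment on the $y$-axis, centered at the origin. Near its endpoints the boundary is given by
\begin{equation}\label{DATA}
y=\pm\big(L/2+f_\pm(x)\big),\qquad f_\pm(x)=\sum_{n\ge2}c_n^\pm x^n .
\end{equation}
We call $f=(L,(c_n^\pm))$ the \emph{data} of $\Omega$. They are defined up to the group $G=\Z_2\times\Z_2$ generated by the reflections in the two axes. By analyticity they determine $\Omega$ up to congruence.

A \emph{rational family} of data is specified by an integer $d$ and by one quotient of polynomials in $\Q[t_1,\dots,t_d]$ for each of $L,c_2^\pm,c_3^\pm,\dots$. Its members are the values of this sequence at the points $t\in\R^d$ where no denominator vanishes. Thus all Taylor coefficients of a member depend on $d$ real parameters.

Our main results are the following.

\begin{theo}\label{MAIN}
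There is a countable union ${\mathcal E}$ of rational families with the following property. If $\Omega,\tilde\Omega\in{\mathcal C}$ and ${\mathcal RES}(\Omega)={\mathcal RES}(\tilde\Omega)$, then either $\Omega$ and $\tilde\Omega$ are congruent or the data of both lie in ${\mathcal E}$.

In particular, $\Omega$ is determined by its resonances in ${\mathcal C}$ whenever the field $\Q(c_n^\pm:n\ge2)$ is not finitely generated.
\end{theo}

\begin{theo}\label{JET}
For every $\Omega\in{\mathcal C}$ there is an integer $N$ such that any $\tilde\Omega\in{\mathcal C}$ with ${\mathcal RES}(\tilde\Omega)={\mathcal RES}(\Omega)$ and $\tilde c_n^\pm=c_n^\pm$ for $n\le N$ is congruent to $\Omega$.
\end{theo}

The criterion in Theorem \ref{MAIN} can be checked on one oval alone. For example, let ${\mathcal O}_+$ be the oval whose radius of curvature, as a function of the normal angle, is
$$1+\sum_{j\ge1}10^{-j}\sqrt{p_j}\,\sin^{2j}\varphi,\qquad p_j=\mbox{the $j$th prime}.$$
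Its Taylor coefficients at $\varphi=0$ generate $\Q(\sqrt2,\sqrt3,\sqrt5,\dots)$. So if $\gamma$ ends at that point, the pair is determined by its resonances, whatever the second oval may be.

For most ovals the position does not matter either. Let $P_0$ be the support function of an oval, and consider the random oval with support function
\begin{equation}\label{RANDOM}
P(\varphi)=P_0(\varphi)+\sum_{n\ge2}\epsilon_n(X_n\cos n\varphi+Y_n\sin n\varphi).
\end{equation}
Here $X_n,Y_n$ are independent and uniform in $[-1,1]$, and the $\epsilon_n>0$ decay exponentially and are small enough that $P+P''>0$.

\begin{cor}\label{AE}
Almost every oval (\ref{RANDOM}) has the following property. Its union with any disjoint oval, in any relative position, is determined by its resonances in ${\mathcal C}$.
\end{cor}

The second oval may be the mirror image of the first. Hence almost all of the pairs in \cite{Z2} are determined among non-symmetric pairs too. Theorem \ref{MAIN} also applies to pairs symmetric under $x\mapsto-x$, a case left aside in \cite{Z2}.

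The proof works equally for the interior problem. Call a bouncing ball orbit $\gamma$ of length $2L$ \emph{admissible} if
\begin{itemize}
\item[(i)] the eigenvalues $z^{\pm1}$ of its linear Poincar\'e map are not roots of unity;
\item[(ii)] for each $r\ge1$, the iterate $\gamma^r$ is the only closed generalized billiard trajectory with length in some neighborhood of $2rL$.
\end{itemize}
Both conditions hold automatically outside two ovals. Let ${\mathcal D}_L$ be the class of bounded simply connected analytic plane domains with an admissible orbit of length $2L$. Their data are again defined by (\ref{DATA}).

\begin{theo}\label{INT}
The set ${\mathcal E}$ can be chosen so that two domains in ${\mathcal D}_L$ with the same Dirichlet spectrum are congruent unless the data of both lie in ${\mathcal E}$.
\end{theo}

The study of this problem at a single orbit began with Colin de Verdi\`ere \cite{CdV1}, who recovered a domain with the two symmetries of an ellipse from the classical Birkhoff normal form. Zelditch \cite{Z1} and Iantchenko--Sj\"ostrand--Zworski \cite{ISZ} derived the corresponding spectral result. Zelditch \cite{Z2,Z3} then treated one mirror symmetry, and Hezari--Zelditch \cite{HZ2} treated central symmetry. Iantchenko \cite{I} described the resonances of two convex analytic obstacles through the quantum normal form. De Simoi--Kaloshin--Leguil \cite{DKL} obtained a related result for the marked length spectrum of several obstacles with axial symmetries. In all these uniqueness theorems both of the domains being compared are symmetric. The problem without symmetry is recorded as open in \cite{Z4}.

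The proofs in \cite{Z2,Z3,HZ2} compute the terms of each wave invariant which contain the highest derivatives of $f_\pm$, and then argue by induction on the order. Without symmetry there are four new coefficients at each step, and the first invariants are too few to start the induction. We therefore work at high order from the outset. The key fact is that a non-congruent pair $(f,\tilde f)$ with equal wave invariants is \emph{isolated}: the equality cannot survive a change of the high Taylor coefficients which respects the symmetries of $f$ and $\tilde f$. An automorphism of $\C$ fixing the low coefficients would produce exactly such a change. So the high coefficients are rational functions of the low ones.

Isolation is a linear statement. By Hadamard's formula, the variation of the invariants of $\gamma^r$ is a sum of integrals over the boundary arcs, whose phases are the lengths of billiard loops (\S\ref{POISSON}). When $r$ is regarded as a variable, the vanishing of this sum resembles an abelian relation of a planar web. We separate its terms by Abel's elimination method (see \cite{P}) in \S\ref{SEP}. The terms are distinct because loop lengths and arc length determine the boundary (\S\ref{LOOPS}). A model for this step is Colin de Verdi\`ere's use of a quantum correction to separate the two sides of a potential well \cite{CdV2}. The use of Hadamard's formula for the wave trace is due to Hezari--Zelditch \cite{HZ1}. The theorems are proved in \S\ref{RECOVER}.

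Several questions remain open. We know of no exceptional pair, but we do not prove that ${\mathcal E}$ can be taken empty. The field criterion says nothing about algebraic curves, for which we obtain only Theorem \ref{JET}. We give no explicit bound for $N$. In Theorem \ref{INT}, admissibility is required of both domains.

\section{Billiards and the lengths of loops}\label{LOOPS}

Until \S\ref{RECOVER} the boundaries need only be smooth, and $f_\pm$ are formal power series. We always assume (i). Since the data are real, $z$ is real or $|z|=1$.

\subsection{Loop functions}

The chord from the point $x$ of the upper arc to the point $x'$ of the lower arc has length
\begin{align*}
\ell(x,x')&=\big((x-x')^2+(L+f_+(x)+f_-(x'))^2\big)^{1/2}\\
&=L+\frac{g_+x^2+g_-x'^2-2xx'}{2L}+\cdots,\qquad g_\pm=1+2Lc_2^\pm .
\end{align*}
The trace of the Poincar\'e map is $T=z+z^{-1}=4g_+g_--2$, so $g_\pm\neq0$ by (i).

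The \emph{return function} $H(x,x')$ of the upper arc is the critical value of $\ell(x,\cdot)+\ell(x',\cdot)-2L$. It is symmetric, and
\begin{equation}\label{QUAD}
H(x,x')=\beta\Big(\frac T4(x^2+x'^2)-xx'\Big)+\cdots,\qquad\beta\ne0,
\end{equation}
with $\beta=1/(2Lg_-)$. The return function of the lower arc is defined in the same way.

Let $H$ be any symmetric complex series of the form (\ref{QUAD}). Let $H_r(x_0,x_r)$ be the critical value of $\sum_{p=0}^{r-1}H(x_p,x_{p+1})$ with respect to $x_1,\dots,x_{r-1}$. The linearized equations are $x_{p+1}-Tx_p+x_{p-1}=0$, and the critical point is non-degenerate because $z^{2r}\ne1$. The \emph{loop function} is $\Lambda_r(x)=H_r(x,x)$. For $x_0=x_r=x$ one finds
\begin{equation}\label{LIN}
x_p=\frac{z^p+z^{r-p}}{1+z^r}\,x+O(x^2),\qquad
\Lambda_r''(0)=\beta(z-z^{-1})\frac{z^r-1}{z^r+1}.
\end{equation}
These constructions commute with changes of the coordinate $x$.

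Write $ds^2=e(x)\,dx^2$ for arc length. Since $H_r$ is symmetric, the loop based at $x$ leaves and returns at the same angle $\theta_r$ to the normal, and
\begin{equation}\label{COS}
\cos\theta_r=\big(1-\Lambda_r'^{\,2}/4e\big)^{1/2}.
\end{equation}

\begin{lem}\label{LOOPLEM}
Let $H\ne\tilde H$ be symmetric series with the same quadratic part (\ref{QUAD}). Then there is an $m$ such that the coefficients of $x^m$ in $\Lambda_r$ and $\tilde\Lambda_r$ differ for all but finitely many $r$.
\end{lem}

\begin{proof}
Let $K$ be the lowest homogeneous part of $H-\tilde H$, of degree $m$. The term of degree $m$ in $\Lambda_r-\tilde\Lambda_r$ is $\sum_pK(x_p,x_{p+1})$, evaluated on the linearized loop (\ref{LIN}).

Put $x=u+v$ and $x'=zu+z^{-1}v$, and write $K=\sum_{a+b=m}K_{ab}u^av^b$. Exchanging $x$ and $x'$ sends $(u,v)$ to $(v/z,zu)$, so $K_{ba}=z^{b-a}K_{ab}$. On the loop, $(u,v)=(z^p,z^{r-p})\,x/(1+z^r)$. Summing the geometric series, we find that $(1+z^r)^m$ times the coefficient in question is
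$$\sum_{a+b=m,\ a\ne b}\frac{2K_{ab}}{z^{a-b}-1}\,z^{ra}+r\,K_{m/2,m/2}\,z^{rm/2},$$
where the last term is absent for odd $m$.

Suppose this vanishes for infinitely many $r$. If $|z|\neq1$, the terms have different growth rates, so $K=0$. If $|z|=1$, the last term must vanish because the others are bounded. What remains is a polynomial in $z^r$ with infinitely many zeros, and again $K=0$. This is a contradiction.
\end{proof}

\subsection{Sheets}

Since $T\ne2$, each arc has exactly two formal coordinates $\pm x$, possibly complex, in which $H(x,x)=x^2/2$. A \emph{sheet} of $f$ is one of the two arcs together with one of these coordinates. So $f$ has four sheets, and $\sigma\in G$ carries them to the sheets of $\sigma f$.

We write $H_i$, $\Lambda_{r,i}$, $e_i$ for the above series in the coordinate of the sheet $i$. On every sheet $\beta=1/(T-2)$. Hence
$$\lambda_r:=\Lambda_{r,i}''(0)$$
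depends only on $T$ and $r$. By (\ref{LIN}), the $\lambda_r$ are non-zero and pairwise distinct.

\begin{lem}\label{SHEETLEM}
Let $f,\tilde f$ have the same $L$. Suppose that a sheet $i$ of $f$ and a sheet $j$ of $\tilde f$ satisfy $H_i=H_j$ and $e_i=e_j$. Then some $\sigma\in G$ carries $f$ to $\tilde f$ and $i$ to $j$.
\end{lem}

\begin{proof}
After applying elements of $G$, we may assume that both sheets lie on the upper arc and that identifying their coordinates preserves the oriented arc length $s$. It remains to show that $L$ and $H(s,s')$ determine $f$.

Parametrize the lower arc by arc length as $Q(\eta)$. Let $\nu$ be its upward normal, with $\nu'=\kappa Q'$. The upper arc is
$$q(s)=Q(\eta(s))+d(s)\,\nu(\eta(s)),\qquad 2d(s)=2L+H(s,s).$$
Put $g=1+\kappa(\eta(s))\,d(s)$, so that $g(0)=g_-\neq0$. From $|q'|=1$ we get $g\eta'=(1-d'^2)^{1/2}$. At $\eta=\eta(s)$ the chord length satisfies $\ell_\eta=0$, $\ell_{\eta\eta}=g/d$ and $\ell_{s\eta}=-g\eta'/d$. Therefore
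$$\partial_1\partial_2H(s,s)=-\frac{\ell_{s\eta}^2}{2\ell_{\eta\eta}}=-\frac{g\eta'^2}{2d}.$$
So we know $d$, $g\eta'$ and $g\eta'^2$, and hence $\eta(s)$, $g$ and $\kappa$. The curvature $\kappa$ determines $Q$, and then $q$ is determined.
\end{proof}

\section{Poisson relation and wave invariants}\label{POISSON}

\subsection{Resonances and the wave trace}

Let $\gamma$ be an admissible orbit of a bounded domain. Let $\hat\rho$ be a cutoff with small support, equal to $1$ near $2rL$. Put $h=i/k$, so that $e^{ikt}=e^{-t/h}$. By the trace formula of Guillemin--Melrose \cite{GM,PS}, as $k\to+\infty$,
\begin{equation}\label{TRACE}
\int\hat\rho(t)e^{ikt}\,Tr\cos(t\sqrt{-\Delta})\,dt\sim B_r\,e^{-2rL/h}\,w_r,\qquad w_r=1+\sum_{j\ge1}w_{r,j}h^j .
\end{equation}
Here $B_r$ is a universal non-zero constant times a Maslov factor times $L\,|2-z^r-z^{-r}|^{-1/2}$.

For an obstacle one uses the relative wave trace. By finite propagation speed, near $t=2rL$ it differs by a smooth function from the wave trace of a large disc with $\Omega$ removed. So (\ref{TRACE}) and everything below apply to it. Its singularities in $t>0$ lie at lengths of closed trajectories \cite{PS}, so for $\Omega\in{\mathcal C}$ the first one is at $2L$. Zworski's Poisson formula \cite[Theorem 1]{Zw} states that, modulo $C^\infty(\R\setminus0)$, the relative trace is the sum of $e^{i\lambda|t|}$ over the resonances $\lambda$ in a conic neighborhood of the real axis.

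Thus ${\mathcal RES}(\Omega)$ determines $L$, all $B_r$ and all $w_r$. From $|B_1|$ and $|B_2|$ we read off $|2-T|$ and $|4-T^2|$, and hence $T$. In the same way, the spectrum of a domain in ${\mathcal D}_L$ determines $T$ and all $w_r$.

\subsection{The invariants and their variation}

Let $\Phi$ be a formal series in one or several variables which begins with a non-degenerate quadratic form $\Phi_2$. Let ${\mathbb E}$ be the Gaussian expectation with covariance $h(\Phi_2'')^{-1}$, defined on monomials by Wick's rule. We write
$$\langle g\rangle_\Phi={\mathbb E}\big[g\,e^{-(\Phi-\Phi_2)/h}\big].$$
This is the stationary phase series of $\int ge^{-\Phi/h}dx$, normalized to begin with $g(0)$.

Let ${\mathcal A}$ be the ring of polynomials in the $c_n^\pm$, $n\ge3$, whose coefficients are rational functions over $\Q$ of $L,c_2^\pm$, regular wherever $L\ne0$ and (i) holds. Give $c_n^\pm$ the \emph{degree} $n-2$. Let ${\mathcal L}(x_0,\dots,x_{2r-1})$ be the length, minus $2rL$, of the closed polygon with vertices alternately on the two arcs. We write $c_n^{(p)}$ for $c_n^+$ when $p$ is even and for $c_n^-$ when $p$ is odd.

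\begin{prop}\label{STRUCT}
{\bf (a)} The invariant $w_{r,j}$ is given by a universal element of ${\mathcal A}$ of degree at most $2j$. Its part of degree $2j$ is the coefficient of $h^j$ in
$${\mathbb E}\exp\Big(-\frac2h\sum_{p=0}^{2r-1}\sum_{n\ge3}c_n^{(p)}x_p^n\Big),$$
where ${\mathbb E}$ is associated with the quadratic part of ${\mathcal L}$.

{\bf (b)} Let $f$ be the data of an admissible orbit. Let $\delta=(\delta_+,\delta_-)$ be a variation of $(f_+,f_-)$ with $\delta_\pm\in x^3\C[[x]]$, and let $u_\pm=\delta_\pm(1+f_\pm'^2)^{-1/2}$ be its normal component. Then
\begin{equation}\label{VAR}
h\,dw_r(f)\delta=-2r\sum_\pm\big\langle u_\pm\,a_r^\pm\big\rangle_{\Lambda_r^\pm}.
\end{equation}
The amplitudes $a_r^\pm\in\C[[x,h]]$ do not depend on $\delta$, and on each arc
\begin{equation}\label{AMP}
a_r(x,0)=\Big(1+\frac{\Lambda_r(x)}{2rL}\Big)\Big(\frac{\partial_1\partial_2H_r(x,x)}{\partial_1\partial_2H_r(0,0)}\Big)^{1/2}\cos\theta_r(x).
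\end{equation}
\end{prop}

\begin{proof}
We use two known facts. The first is Hadamard's formula for the wave trace \cite[Lemma 1]{HZ1}. If the boundary moves with outward normal velocity $u$, then the derivative of $Tr\cos(t\sqrt{-\Delta})$ is
\begin{equation}\label{HAD}
\frac t2\int u(q)\,\partial_{\nu_1}\partial_{\nu_2}S(t,q,q)\,ds(q),
\end{equation}
where $S$ is the kernel of $\sin(t\sqrt{-\Delta})/\sqrt{-\Delta}$.

The second is the geometric optics parametrix \cite{Ch,GM,PS}, as applied to (\ref{HAD}) in \cite{HZ1}. After the integration in $q$, only closed trajectories contribute singularities. Near a transversally reflected ray, the solution is a sum of successively reflected waves, each being the outgoing wave which cancels the boundary value of the preceding one. The construction is uniform under small smooth changes of the boundary. For a fixed $r$, condition (ii) persists under such changes, since $\gamma^r$ is non-degenerate. So (\ref{TRACE}) may be differentiated term by term, and we only have to follow the coefficients through the construction.

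Give weight $1$ to the variables $x$ and $\xi$, and weight $2$ to $h$. Let $\W_m$ be the set of formal series over ${\mathcal A}$, with finitely many terms of each weight, in which every monomial satisfies
$$\mbox{weight}-\mbox{degree}\ge m.$$
Negative powers of $h$ are allowed. We identify a series in $(x,\xi,h)$ with the operator obtained by placing $\xi=-h\partial_x$ on the right. Composition and transposition respect this filtration. So does conjugation by $e^{\phi(x)/h}$ for $\phi\in\W_2$. We have $f_\pm\in\W_2$, and
\begin{equation}\label{ELL}
\ell(x,x')\equiv L+f_+(x)+f_-(x')+\frac{(x-x')^2}{2L}\pmod{\W_4}.
\end{equation}

\emph{One reflection.} Let ${\mathcal N}$ be the semiclassical pseudodifferential operator which takes the boundary value of a wave $v$ leaving the lower arc to $-h\partial_\nu v$, where $\nu$ is the inward normal. Test it on the plane waves $e^{-(x\xi+y\zeta)/h}$, with $\zeta=(1-\xi^2)^{1/2}$. This gives the operator identity
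$${\mathcal N}\circ e^{f_-\zeta/h}=(1+f_-'^2)^{-1/2}(\zeta+f_-'\xi)\,e^{f_-\zeta/h}.$$
Since $f_-(\zeta-1)/h\in\W_2$, both $e^{f_-\zeta/h}$ and the right side lie in $e^{f_-/h}(1+\W_2)$. Hence ${\mathcal N}\in1+\W_2$. The same holds on the upper arc, and for the operator ${\mathcal N}'$ which takes an arriving wave to $h\partial_\nu v$.

\emph{One passage.} By Green's formula, the wave leaving an arc equals
$$h^{-1}\int(h\partial_\nu G_0+{\mathcal N}^tG_0)\,v\,ds.$$
Here the free Green's function has the expansion $G_0\sim C(h/\ell)^{1/2}e^{-\ell/h}(1-h/8\ell+\cdots)$, with rational coefficients. So the operator $\Pi$ which gives the value of this wave on the opposite arc has a kernel in $Ch^{-1/2}e^{-\ell/h}(1+\W_2)$. With respect to arc length, its leading amplitude is a constant times
$$\ell^{-1/2}\cos\theta'=(\cos\theta'/\cos\theta)^{1/2}\,|\partial_s\partial_{s'}\ell|^{1/2},$$
where $\theta'$ and $\theta$ are the angles of departure and arrival.

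\emph{The $r$th return.} The Fourier transform in $t>0$ of $\partial_{\nu_1}\partial_{\nu_2}S$ is the kernel of the Dirichlet-to-Neumann map of the domain. The part belonging to $\gamma^r$ is therefore the kernel of $\pm h^{-1}({\mathcal N}+{\mathcal N}')\Pi^{2r}$. Apply stationary phase in the $2r-1$ intermediate variables. The cosines telescope, and the factors $|\partial_s\partial_{s'}\ell|^{1/2}$ compose to $|\partial_s\partial_{s'}H_r|^{1/2}$. The operator ${\mathcal N}+{\mathcal N}'$ contributes $2\cos\theta_r$. The factor $t$ in (\ref{HAD}) acts as $h^2\partial_h$ and contributes $2rL+\Lambda_r$ to leading order. Hence the variation of (\ref{TRACE}) is
$$h^{-1}e^{-2rL/h}\sum_\pm C_\pm\langle u_\pm a_r^\pm\rangle_{\Lambda_r^\pm},$$
with leading amplitudes (\ref{AMP}).

Take $\delta_+=1$ and $\delta_-=0$ near the endpoints. This variation is $\partial_L$, with the $c_n^\pm$ fixed. Comparing leading terms gives $C_+=-2rB_r$, and likewise $C_-=-2rB_r$. Variations of order at least $3$ change neither $L$ nor $B_r$. This proves (b) for real $\delta$, and the complex case follows by linearity.

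The same variation $\partial_L$, written with all $2r$ integrations, gives
$$w_r-\frac h{2r}\big(\partial_L+\partial_L\log B_r\big)w_r=\langle A\rangle_{\mathcal L},\qquad A\in1+\W_2 .$$
Wick's rule preserves weights, and $\partial_L\log B_r$ is an element of ${\mathcal A}$ of degree $0$. Solving for the $w_{r,j}$ successively and using (\ref{ELL}), we obtain (a).
\end{proof}

\section{Separating the sheets}\label{SEP}

We write $\ord$ for the order of vanishing of a series. For a vector of series it denotes the least order of a component. We call a variation $\delta$ of $f$ \emph{invariant} if it is fixed by the stabilizer $G_f$ of $f$ in $G$. When $f$ has no symmetry, every variation is invariant.

\begin{prop}\label{KEY}
Let $f,\tilde f$ be the data of admissible orbits with the same $L$ and $T$, and suppose that $\tilde f\notin Gf$. Then there are integers $N_0,D$ with the following property. If $\delta,\tilde\delta$ are invariant complex variations and $N=\ord(\delta,\tilde\delta)$ satisfies $N_0\le N<\infty$, then for some $r$ the series
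\begin{equation}\label{DIFF}
h\,\big(dw_r(f)\delta-dw_r(\tilde f)\tilde\delta\big)
\end{equation}
has a non-zero term $h^j$ with $2j\le N+D$. The same holds for a single $f$, with $\tilde f$ and $\tilde\delta$ omitted.
\end{prop}

The proof occupies the rest of this section.

\subsection{Operators on power series}

Let $F$ be a field of characteristic zero. Let $\PP^m$ be the set of operators on $F[[y]]$ of the form
$$Py^N=\sum_{n\ge0}p_n(N)\,y^{N+n}\qquad(N\ge0),$$
where each $p_n$ is a rational function of degree at most $m$ with poles only at negative integers. The \emph{symbol} of $P$ is
$$S(P)=\sum_{n\geq 0}\big(N^{-m}p_n(N)\big)\big|_{N=\infty}\;y^n\in F[[y]].$$
Multiplication operators lie in $\PP^0$, and $y\partial_y\in\PP^1$ has symbol $1$. We have $\PP^m\PP^{m'}\subset\PP^{m+m'}$, and symbols multiply. Consequently $[\PP^m,\PP^{m'}]\subset\PP^{m+m'-1}$.

\begin{lem}\label{ORDER}
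Let $P$ be an $M\times M$ matrix over $\PP^m$ with $\det S(P)\ne0$, and put $D=\ord\det S(P)$. Then there is an $N_0$ such that $\ord PU\le\ord U+D$ for every non-zero $U\in F[[y]]^M$ with $\ord U\ge N_0$.
\end{lem}

\begin{proof}
Let $T_n(N)$ be the matrix of $P$ on $y^NF[[y]]^M/y^{N+n}F[[y]]^M$. Its entries are rational in $N$. Let $\kappa_n$ be its nullity over $F(N)$, with $\kappa_0=0$. At $N=\infty$, the matrix $N^{-m}T_n(N)$ becomes multiplication by $S(P)$ on $(F[[y]]/y^n)^M$. By the Smith normal form, that map has nullity at most $D$. Hence $\kappa_n\le D$ for all $n$.

The vectors in $\ker T_{n+1}(N)$ with no $y^N$ term form $\ker T_n(N+1)$. So $\kappa_n$ is non-decreasing, and $\kappa_{n+1}=\kappa_n$ for some $n\le D$. For this $n$ and all large integers $N$, the two kernels have their generic dimensions and therefore coincide. Thus no vector of order exactly $N$ lies in $\ker T_{n+1}(N)$.
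\end{proof}

\subsection{Reduction to a common phase}

Formula (\ref{AMP}) keeps its form under a change of coordinate. So we may rewrite (\ref{VAR}) as a sum over sheets, each arc being counted twice. Let $u_i$ and $a_{r,i}$ be the normal component and the amplitude on the sheet $i$. Define $x_{r,i}(y)=y+O(y^2)$ and $\alpha_{r,i,j}(y)$ by
$$\Lambda_{r,i}(x_{r,i}(y))=\tfrac12\lambda_ry^2,\qquad
a_{r,i}(x_{r,i}(y),h)\,x_{r,i}'(y)=\sum_{j\geq 0}h^j\alpha_{r,i,j}(y).$$
Write $\langle\cdot\rangle_r$ for the bracket with phase $\lambda_ry^2/2$. It kills odd powers of $y$, and
\begin{equation}\label{MOM}
\langle y^{2n}\rangle_r=(2n-1)!!\,(h/\lambda_r)^n .
\end{equation}
Hence $h\langle g\rangle_r=\langle J_rg\rangle_r$, where $J_ry^N=\lambda_ry^{N+2}/(N+1)$. Put $\epsilon_i=1$ for the sheets of $f$ and $\epsilon_i=-1$ for those of $\tilde f$. Then (\ref{DIFF}) equals $-r\langle E_r\rangle_r$, where
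\begin{equation}\label{E}
E_r=\sum_i\epsilon_i\,P_{r,i}(u_i\circ x_{r,i}),\qquad P_{r,i}=\sum_{j\geq 0}J_r^{\,j}\circ\alpha_{r,i,j}.
\end{equation}
Since $J_r\in\PP^{-1}$, the operator $P_{r,i}$ lies in $\PP^0$ and has symbol $\alpha_{r,i,0}$.

The substitution $y\mapsto-y$ exchanges the contributions of the two sheets of an arc, so $E_r$ is even. By (\ref{MOM}), it therefore suffices to prove that $\ord E_r\le N+D$ for some $r$.

\subsection{Differentiation with respect to $r$}

We would like to differentiate (\ref{E}) in $r$ without computing how the amplitudes depend on $r$. This can be done algebraically. Fix a non-principal ultrafilter on the positive integers. Let $F$ be the field of complex sequences indexed by $r$, modulo those which vanish on a set of the ultrafilter. The constant sequences form a subfield $\C\subset F$. A sequence with only finitely many zeros is non-zero in $F$.

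Dropping the index $r$, we obtain $\lambda\in F$, series $\Lambda_i,x_i,E$ over $F$, and operators $P_i\in\PP^0$. The series $u_i$ and $e_i$ have coefficients in $\C$. It is enough to prove that $\ord E\le N+D$.

The series $\Lambda_i$ and $x_i$ depend only on $H=H_i$, and we denote them by $\Lambda_H$ and $x_H$. For two different return functions $H,\tilde H$ among the $H_i$, put $\chi=x_H\circ x_{\tilde H}^{-1}$. Then $\chi'(0)=1$ and $\Lambda_H\circ\chi=\Lambda_{\tilde H}$.

We claim that $\chi\notin\C[[x]]$. Otherwise Lemma \ref{LOOPLEM} would give $H(\chi(x),\chi(x'))=\tilde H(x,x')$. On the diagonal this reads $\chi^2=x^2$, so $\chi=x$ and $H=\tilde H$, a contradiction. Also $\lambda\notin\C$, because the $\lambda_r$ are distinct.

Every element of $F\setminus\C$ is transcendental over $\C$, so some $\C$-linear derivation of $F$ does not annihilate it. Taking a generic linear combination, we find one such derivation $\dd$ with $\dd\lambda\neq0$ and with $\dd\chi\ne0$ for each of the finitely many $\chi$ above. Here $\dd$ acts on series coefficientwise. Define
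$$X_H=\dd-\omega_H\,y\partial_y,\qquad\omega_H=\frac{\dd x_H}{y\,x_H'}\in F[[y]].$$
The chain rule gives
\begin{equation}\label{CHAIN}
X_H(g\circ x_H)=(\dd g)\circ x_H\qquad(g\in F[[x]]).
\end{equation}
In particular $X_Hx_H=0$, whereas $X_{\tilde H}x_H=(\dd\chi)\circ x_{\tilde H}\ne0$. Therefore
\begin{equation}\label{DISTINCT}
\omega_H\ne\omega_{\tilde H}\quad\mbox{whenever}\quad H\ne\tilde H .
\end{equation}

\subsection{Elimination}

Group the sheets into classes $c$ according to the pair $(H_i,e_i)$. By Lemma \ref{SHEETLEM} and the assumption $\tilde f\notin Gf$, the sheets of a class belong to the same data and are related by symmetries of those data. Since $\delta$ and $\tilde\delta$ are invariant, $u_i$ depends only on the class. Thus
$$E=\sum_cP_cU_c,\qquad U_c=u_c\circ x_{H_c},\qquad P_c=\sum_{i\in c}\epsilon_iP_i .$$
The vector $U=(U_c)$ has order $N$, and $X_{H_c}U_c=0$ by (\ref{CHAIN}). For $H_c=H$, formulas (\ref{COS}) and (\ref{AMP}) give
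\begin{equation}\label{SYMB}
S(P_c)=n_c\,b_H\cdot\big(1-\psi_H/e_c\big)^{1/2}\circ x_H,\qquad\psi_H=\tfrac14\Lambda_H'^{\,2}.
\end{equation}
Here $n_c$ is a non-zero integer, and $b_H$ is a unit which depends only on $H$.

For $P\in\PP^m$ we have
\begin{equation}\label{ABEL}
X_H(PU_c)=\big([X_{H_c},P]+(\omega_{H_c}-\omega_H)\,y\partial_y\,P\big)U_c .
\end{equation}
The commutator lies in $\PP^m$. When $m=0$ its symbol is $X_{H_c}S(P)$, because $P-S(P)\in\PP^{-1}$. So $X_H$ does not raise the index $m$ if $H=H_c$. If $H\ne H_c$, it raises $m$ by one and multiplies the symbol by $\omega_{H_c}-\omega_H$.

Suppose that $n$ distinct return functions occur, and that $H$ occurs in $m_H\le8$ classes. For $0\le l<m_H$, apply to $E$ the operator
$$Y_{H,l}=\Big(\prod_{\tilde H\ne H}X_{\tilde H}^{\,8}\Big)X_H^{\,l},$$
with the product taken in any order. By (\ref{ABEL}),
$$Y_{H,l}E=\sum_cP_{H,l,c}\,U_c,\qquad P_{H,l,c}\in\PP^{8(n-1)},$$
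and the $P_{H,l,c}$ form a square matrix ${\bf P}$. If $H_c\ne H$, the entry lies in $\PP^{8(n-2)+l}$, so its symbol in $\PP^{8(n-1)}$ is zero. If $H_c=H$, its symbol is
$$\prod_{\tilde H\ne H}(\omega_H-\omega_{\tilde H})^8\cdot X_H^{\,l}S(P_c).$$
Thus $S({\bf P})$ is block diagonal. By (\ref{CHAIN}), (\ref{DISTINCT}) and (\ref{SYMB}), the determinant of the block $H$ is non-zero provided that the series $(1-\psi_H/e_c)^{1/2}$ have non-zero Wronskian with respect to $\dd$.

Now $\psi_H=\lambda^2x^2/4+\cdots$, so $\dd\psi_H\ne0$. We may therefore replace $\dd$ by the derivation $\dd'=(\dd\psi_H)^{-1}\dd$ of $F((x))$, which changes the Wronskian by a non-zero factor. We have $\dd'\psi_H=1$ and $\dd'e_c=0$, so
$$\dd'^{\,l}(1-\psi_H/e_c)^{1/2}=(-1)^l\,l!\binom{1/2}{l}\,(e_c-\psi_H)^{-l}\,(1-\psi_H/e_c)^{1/2}.$$
The Wronskian is thus a non-zero multiple of the Vandermonde determinant of the series $(e_c-\psi_H)^{-1}$. These are distinct, because the $e_c$ with $H_c=H$ are distinct. Hence $\det S({\bf P})\ne0$.

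The matrix ${\bf P}$ does not depend on $\delta,\tilde\delta$, and the operators $Y_{H,l}$ do not lower the order of a series. With $N_0$ and $D$ from Lemma \ref{ORDER}, we conclude that
$$\ord E\le\ord{\bf P}U\le N+D.$$
This proves Proposition \ref{KEY}. \qed

\section{Recovering the obstacles}\label{RECOVER}

We shall use the following consequence of Proposition \ref{STRUCT}(a). If $\ord\delta\geq N\ge3$, a product of two coefficients of $\delta$ has degree at least $2N-4$. Hence
\begin{equation}\label{TAYLOR}
w_{r,j}(f+\delta)-w_{r,j}(f)=dw_{r,j}(f)\delta\qquad\mbox{for }j<N-2\mbox{ and all }r.
\end{equation}

\subsection{The exceptional families}

We prove Theorems \ref{MAIN} and \ref{INT} together. Call $(f,\tilde f)$ \emph{ambiguous} if $f,\tilde f$ are the data of admissible orbits with the same $L$, $T$ and $w_r$ for all $r$, and $\tilde f\notin Gf$. A closed analytic curve is determined by any of its germs. So, by \S\ref{POISSON}, the data of two non-congruent obstacles or domains as in the theorems form an ambiguous pair. We must cover the members of all ambiguous pairs by countably many rational families.

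\begin{lem}\label{ISOL}
For each ambiguous pair $(f,\tilde f)$ there is an $N_1$ with the following property. If $\delta,\tilde\delta$ are invariant complex variations of order at least $N_1$, and $w_r(f+\delta)=w_r(\tilde f+\tilde\delta)$ for all $r$, then $\delta=\tilde\delta=0$.
\end{lem}

\begin{proof}
Take $N_1=\max(N_0,D+3)$, and suppose that $N=\ord(\delta,\tilde\delta)$ is finite. By (\ref{TAYLOR}), the series (\ref{DIFF}) is $O(h^{N-1})$ for every $r$. Proposition \ref{KEY} then gives $2N-2\le N+D$, which is false.
\end{proof}

Let $t\in\R^d$ be the vector formed by $L$ and the coefficients $c_n^\pm,\tilde c_n^\pm$ with $n<N_1$. Let $\phi$ be a field automorphism of $\C$ which fixes $t$. Since the $w_{r,j}$ are defined over $\Q$, we have $w_r(\phi f)=w_r(\phi\tilde f)$. The group $G$ acts on the coefficients by signed permutations, so the variations $\phi f-f$ and $\phi\tilde f-\tilde f$ are invariant. By Lemma \ref{ISOL} they vanish.

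Every complex number outside $\Q(t)$ is moved by some automorphism of $\C$ which fixes $t$. Hence all coefficients of $f$ and $\tilde f$ lie in $\Q(t)$. Writing each as a quotient of polynomials in $t$, we obtain two rational families, containing $f$ and $\tilde f$ respectively.

To each ambiguous pair attach its \emph{type}. This consists of $N_1$, the groups $G_f$ and $G_{\tilde f}$, and the ideal of rational polynomials vanishing at $t$. Such ideals are finitely generated, so there are countably many types.

Let $(f',\tilde f')$ be another ambiguous pair of the same type, with vector $t'$. The ideals agree, so there is an automorphism $\phi$ of $\C$ with $\phi t=t'$. Applying Lemma \ref{ISOL} to $(f',\tilde f')$, we get $f'=\phi f$ and $\tilde f'=\phi\tilde f$. So the coefficients of $f',\tilde f'$ are given by the same quotients, evaluated at $t'$. Two rational families therefore suffice for each type, and we let ${\mathcal E}$ be their union.

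Finally, the coefficients of a member of a rational family lie in a finitely generated field, and a subfield of such a field is finitely generated. This completes the proof of Theorems \ref{MAIN} and \ref{INT}. \qed

\subsection{Determination by a finite jet}

Suppose that Theorem \ref{JET} fails for $\Omega$, with data $f$. Then for a sequence $N\to\infty$ there are real variations $\delta$ of order exactly $N$ with $w_r(f+\delta)=w_r(f)$ for all $r$. If $f$ has no symmetry, this already contradicts (\ref{TAYLOR}) and Proposition \ref{KEY}. In general we need the first quadratic term.

Let $\delta^0$ be the average of $\delta$ over $G_f$. Since $w_r$ is $G$-invariant, $dw_r(f)\delta=dw_r(f)\delta^0$. For large $N$, Proposition \ref{KEY} and (\ref{TAYLOR}) give
\begin{equation}\label{HIGH}
\ord\delta^0\ge2N-2-D.
\end{equation}
Let $\delta_N^\pm$ be the coefficient of $x^N$ in $\delta_\pm$. By Proposition \ref{STRUCT}(a), the equation for $j=N-2$ is
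\begin{equation}\label{SECOND}
dw_{r,N-2}(f)\delta^0+2h^{-N}\,{\mathbb E}\Big[\Big(\sum_{p=0}^{2r-1}\delta_N^{(p)}x_p^N\Big)^2\Big]=0 .
\end{equation}

The obstacles are convex, so $g_\pm>1$. Put $\cosh\mu=(g_+g_-)^{1/2}$, with $\mu>0$. The quadratic part of ${\mathcal L}$ is $L^{-1}\sum_p(g_\pm x_p^2-x_px_{p+1})$, with alternating subscripts. It is positive definite, and inverting it shows that $x_{p'}$ and $x_{p'+p}$ have correlation
$$\varrho_{r,p}=\frac{\cosh(r-p)\mu}{\cosh r\mu}=\cosh p\mu-\sinh p\mu\,\tanh r\mu\qquad(0\le p<2r).$$
Rescale the $x_p$ by the linear parts of the sheet coordinates, which are real and independent of $r$. Then each $x_p$ has variance $h/\lambda_r$, and $\delta_N^\pm$ become real numbers $\alpha_\pm$, not both zero.

For standard Gaussian variables $X,Y$ with correlation $\varrho\in(0,1]$, put
$$\Gamma_N(\varrho)=\frac{{\mathbb E}[X^NY^N]}{(2N-1)!!}.$$
It is positive by Wick's rule, and $\Gamma_N(1)=1$. We can write $XY=\frac{1+\varrho}2U^2-\frac{1-\varrho}2V^2$ with $U,V$ independent standard Gaussians. Passing to polar coordinates, we see that $\Gamma_N(\varrho)^{1/N}\to(1+\varrho)/2$.

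For $r\ge2$, let $\Sigma^{ev}_r$ and $\Sigma^{od}_r$ be the sums of $\Gamma_N(\varrho_{r,p})$ over the even and the odd $p$ with $0<p<2r$. Then
$$(\Sigma^{ev}_r)^{1/N}\to m_r^{ev}=\frac{1+\varrho_{r,2}}2,\qquad
(\Sigma^{od}_r)^{1/N}\to m_r^{od}=\frac{1+\varrho_{r,1}}2 .$$
Both limits are strictly decreasing in $r$. Their ratio is a M\"obius function of $\tanh r\mu$, non-constant because $\tanh\mu\ne\tanh(\mu/2)$. So the ratios for different $r$ are different.

The first term of (\ref{SECOND}) is $-r(2N-3)!!\,\lambda_r^{1-N}$ times the coefficient of $y^{2N-2}$ in the series (\ref{E}) formed with $\delta^0$. By (\ref{HIGH}), this coefficient is a linear combination of the coefficients of the four $u_i$ in degrees $2N-2-D,\dots,2N-2$. For fixed $r$, the weights in this combination are rational functions of $N$. Dividing (\ref{SECOND}) by $2r(2N-1)!!\,\lambda_r^{-N}$, we obtain
\begin{equation}\label{FINAL}
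\sum_{l=1}^MR_{r,l}(N)\,v_l+(\alpha_+^2+\alpha_-^2)\,\Sigma_r^{ev}+2\alpha_+\alpha_-\,\Sigma_r^{od}=0 .
\end{equation}
Here $M=4(D+1)+1$, the $R_{r,l}$ are rational functions, and the numbers $v_l$ do not depend on $r$. The term $p=0$ has been included in the first sum.

Take any $M+1$ consecutive values of $r\ge2$. The corresponding rows $(R_{r,l})_l$ satisfy a non-trivial linear relation over $\C(N)$. Let $r_1$ be the least index occurring in it, and apply the relation to (\ref{FINAL}). The first sum disappears, and in each of the other two the term $r_1$ dominates exponentially. Hence
$$\Big|\frac{2\alpha_+\alpha_-}{\alpha_+^2+\alpha_-^2}\Big|^{1/N}\longrightarrow\frac{m^{ev}_{r_1}}{m^{od}_{r_1}}$$
along our sequence. A disjoint set of $M+1$ values of $r$ gives a different limit for the same quantity. This contradiction proves Theorem \ref{JET}. \qed

\subsection{Random ovals}

It remains to prove Corollary \ref{AE}. Fix one of the rational families in ${\mathcal E}$, with $d$ parameters. We show that almost surely no germ of the oval (\ref{RANDOM}) occurs as $f_+$ or $f_-$ in this family.

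Put $M=2d+6$. The $M$-jet of the radius of curvature $P+P''$ at a point is, up to orientation, a rational function of the graph coefficients $c_2,\dots,c_{M+2}$ there. For germs in the family, this jet therefore lies in a fixed real algebraic set $Z$ of dimension at most $d$.

Freeze all the random variables except $X=(X_2,\dots,X_{d+3})$. A non-zero trigonometric polynomial of degree at most $d+3$ cannot vanish to order $M+1$. So for each $\varphi$ the $M$-jet at $\varphi$ is an injective affine function of $X$. The set of $(X,\varphi)$ for which it lies in $Z$ is then a real analytic set of dimension at most $d+1$, and its projection to $\R^{d+2}$ has measure zero.

By Fubini's theorem, the closed event that the jet lies in $Z$ for some $\varphi$ has probability zero. There are countably many families, so the corollary follows from Theorem \ref{MAIN}. \qed

\begin{thebibliography}{CdV2}

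\bibitem[Ch]{Ch} J. Chazarain, Construction de la param\'etrix du probl\`eme mixte hyperbolique pour l'\'equation des ondes, C. R. Acad. Sci. Paris 276 (1973).

\bibitem[CdV1]{CdV1} Y. Colin de Verdi\`ere, Sur les longueurs des trajectoires p\'eriodiques d'un billard, in \emph{G\'eom\'etrie symplectique et de contact}, Hermann, 1984.

\bibitem[CdV2]{CdV2} Y. Colin de Verdi\`ere, A semi-classical inverse problem II: reconstruction of the potential, in \emph{Geometric Aspects of Analysis and Mechanics}, Progr. Math. 292, Birkh\"auser, 2011.

\bibitem[DKL]{DKL} J. De Simoi, V. Kaloshin and M. Leguil, Marked length spectral determination of analytic chaotic billiards with axial symmetries, Invent. Math. 233 (2023); arXiv:1905.00890.

\bibitem[GM]{GM} V. Guillemin and R. B. Melrose, The Poisson summation formula for manifolds with boundary, Adv. Math. 32 (1979), 204--232.

\bibitem[HZ1]{HZ1} H. Hezari and S. Zelditch, $C^\infty$ spectral rigidity of the ellipse, Anal. PDE 5 (2012); arXiv:1007.1741.

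\bibitem[HZ2]{HZ2} H. Hezari and S. Zelditch, Centrally symmetric analytic plane domains are spectrally determined in this class, arXiv:2104.08534.

\bibitem[I]{I} A. Iantchenko, Scattering poles near the real axis for two strictly convex obstacles, arXiv:math/0702022.

\bibitem[ISZ]{ISZ} A. Iantchenko, J. Sj\"ostrand and M. Zworski, Birkhoff normal forms in semi-classical inverse problems, Math. Res. Lett. 9 (2002); arXiv:math/0201190.

\bibitem[PS]{PS} V. Petkov and L. Stoyanov, \emph{Geometry of the Generalized Geodesic Flow and Inverse Spectral Problems}, 2nd ed., Wiley, 2017.

\bibitem[P]{P} L. Pirio, Abelian functional equations, planar web geometry and polylogarithms, arXiv:math/0212146.

\bibitem[Z1]{Z1} S. Zelditch, Spectral determination of analytic bi-axisymmetric plane domains, Geom. Funct. Anal. 10 (2000); arXiv:math/9901005.

\bibitem[Z2]{Z2} S. Zelditch, Inverse resonance problem for $\Z_2$-symmetric analytic obstacles in the plane, arXiv:math/0202075.

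\bibitem[Z3]{Z3} S. Zelditch, Inverse spectral problem for analytic domains II: $\Z_2$-symmetric domains, Ann. of Math. 170 (2009); arXiv:math/0111078.

\bibitem[Z4]{Z4} S. Zelditch, Survey of the inverse spectral problem for the Notices of the ICCM, arXiv:1504.02000.

\bibitem[Zw]{Zw} M. Zworski, Poisson formula for resonances in even dimensions, Asian J. Math. 2 (1998); arXiv:math/9901093.

\end{thebibliography}

\end{document}
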